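# Uniform homeomorphism between subspaces of $\ell_p$: a complete invariant and its Borel complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We show that two closed subspaces of $\ell_p$, $1<p<\infty$, are uniformly homeomorphic if and only if they have isomorphic ultrapowers. No approximation property is assumed. We also show that two $c_0$-sums, or two $\ell_p$-sums with $1\le p<\infty$, of finite-dimensional spaces are isomorphic as soon as they have isomorphic ultrapowers. Both classification problems are therefore Borel reducible to $E_{K_\sigma}$. This matches the lower bound found by Ferenczi and Galego for $c_0$ and for $p<2$.*

## 1. Introduction

This paper is about upper bounds for the complexity of classifying subspaces of the classical sequence spaces. A lower bound comes from one well-chosen family of examples. An upper bound needs a complete invariant, and ours is the isomorphism type of the ultrapowers.

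**1.1. Borel reducibility and the relation $E_{K_\sigma}$.** Let $R$ and $R'$ be equivalence relations on standard Borel spaces. Then $R$ is *Borel reducible* to $R'$ if some Borel map $f$ satisfies $xRy\Leftrightarrow f(x)R'f(y)$. The relations are *Borel bireducible* if each reduces to the other. The closed subspaces of a separable Banach space form a standard Borel space under the Effros structure.

Rosendal [Ro] proved that there is a $K_\sigma$ equivalence relation $E_{K_\sigma}$ to which all others reduce. It is Borel, and hence far below the complete analytic equivalence relation.

**1.2. Isomorphism between subspaces of $c_0$ and $\ell_p$.** Ferenczi and Galego [FG] reduced $E_{K_\sigma}$ to isomorphism between subspaces of $c_0$, and between subspaces of $\ell_p$ for $1\le p<2$. Their spaces are $c_0$-sums and $\ell_p$-sums of finite-dimensional spaces. They observed that their method, which rests on equivalence of bases, cannot give more, and they reached higher complexity by moving to $L_p$.

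Ferenczi, Louveau and Rosendal [FLR] later showed that isomorphism between all separable Banach spaces is complete analytic. Cuellar Carrera [C] reduced the relation $E_0$ to isomorphism between subspaces of $\ell_p$ for $p>2$. All of these results are lower bounds.

**1.3. Uniform homeomorphism and local structure.** By Ribe's theorem [Ri1], uniformly homeomorphic spaces have the same finite-dimensional subspaces, up to a constant. Heinrich and Mankiewicz [HM] refined this by means of ultrapowers. There is no general converse: for $p\ne2$ the spaces $\ell_p$ and $L_p$ have isomorphic ultrapowers and are not uniformly homeomorphic (see [BL, Chapter 10]).

For $1<p<\infty$, the space $\ell_p$ is determined by its uniform structure [JLS], and so are certain $\ell_p$-sums of finite-dimensional spaces [K2]. On the other hand, for $p\neq2$ Kalton [K1] used the failure of the approximation property to find two subspaces of $\ell_p$ which are uniformly homeomorphic and not isomorphic. So the uniform classification of subspaces of $\ell_p$ differs from the linear one.

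Gao, Jackson and Sarı [GJS] reduced $E_{K_\sigma}$ to uniform homeomorphism between separable spaces. They also showed that the invariant in Ribe's theorem has complexity exactly $E_{K_\sigma}$.

**1.4. Results and organization.** In Section 2 we reduce isomorphism of ultrapowers to $E_{K_\sigma}$. We also check that it is a coarse invariant of superreflexive spaces.

Section 3 contains the main result, a converse to Ribe's theorem (Theorem 3.6 and Corollary 3.7).

> *For arbitrary closed subspaces of $\ell_p$, $1<p<\infty$, uniform homeomorphism, coarse equivalence and isomorphism of ultrapowers are the same relation. It is Borel reducible to $E_{K_\sigma}$, and Borel bireducible with $E_{K_\sigma}$ when $1<p<2$.*

The proof glues homogeneous maps along the radius, as Ribe did in [Ri2]. It uses almost linear maps in place of the approximation property, following Kalton [K1, K3]. The main additional step turns approximate retractions into exact homeomorphisms. It is a quantitative relative of the inductive convergence criterion of infinite-dimensional topology.

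Section 4 treats linear isomorphism (Theorem 4.4 and Corollary 4.5). In particular, the bound of [FG] is exact for the class of spaces in which it was found, including the cases of $c_0$ and $\ell_1$. The tools are the blocking technique of Johnson and Zippin [JZ1] and an Eilenberg swindle. Section 5 collects consequences and questions.

**1.5. Notation and standard facts.** Spaces are real, subspaces are closed, and $\simeq$ denotes isomorphism. An *$\ell_p$-sum* always means an $\ell_p$-sum of a sequence of finite-dimensional spaces. For $p=\infty$ it means a $c_0$-sum. The partial sum projections of a finite-dimensional decomposition are denoted by $P_i$. A map $f$ is *homogeneous* if $f(\lambda x)=\lambda f(x)$ for all real $\lambda$.

Two spaces are *coarsely equivalent* if there are maps in both directions which satisfy $\|fx-fx'\|\le K\|x-x'\|+K$, and whose compositions are at bounded distance from the identities. Uniformly homeomorphic spaces are coarsely equivalent. We write $Y\simeq_{\rm ult}Z$ if $Y_{\mathcal U}\simeq Z_{\mathcal U}$ for some ultrafilter $\mathcal U$.

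We use the following facts.

**(F1)** [H] If $Y$ is superreflexive, then $Y_{\mathcal U}$ is reflexive and $(Y_{\mathcal U})^*=(Y^*)_{\mathcal U}$. So every finite-rank operator from $Y_{\mathcal U}$ to $Z_{\mathcal U}$ is an ultraproduct of operators. For arbitrary $Y$, local duality gives an ultraproduct of operators, of at most twice the norm, which agrees with the given finite-rank operator on a prescribed finite-dimensional subspace.

**(F2)** [BBHU] The complete theories ${\rm Th}(Y)$ of Banach spaces in continuous logic form a compact metrizable space. The theory of an ultraproduct is the limit of the theories. The completed union of an elementary chain is an elementary extension of each term. Spaces with the same theory have isometric ultrapowers with respect to some common ultrafilter.

**(F3)** [L] Every separable subspace of a reflexive space lies in a separable $1$-complemented subspace.

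**(F4)** [P] Let $h$ be a real Lipschitz function on a reflexive space, with $h(a+tv)-h(a)>ct$ for some $a,v$ and $t>0$. Then $h$ is Fréchet differentiable at some point $x$ with $h'(x)v>c$.

## 2. Reduction of isomorphism of ultrapowers to $E_{K_\sigma}$

**Proposition 2.1:** *The relation $\simeq_{\rm ult}$ between separable Banach spaces is Borel reducible to $E_{K_\sigma}$.*

*Proof.* Let $R_K$ be the set of pairs $({\rm Th}(A),{\rm Th}(B))$ such that $A$ and $B$ are $K$-isomorphic. Taking ultraproducts shows that $R_K$ is closed. So $R=\bigcup_K R_K$ is $K_\sigma$.

Suppose that $A\simeq B$, ${\rm Th}(B)={\rm Th}(B')$ and $B'\simeq C$. By (F2), $A_{\mathcal U}\simeq C_{\mathcal U}$ for some $\mathcal U$. Hence $R$ is an equivalence relation. An iterated ultrapower is an ultrapower, so two applications of (F2) give
$$Y\simeq_{\rm ult}Z\iff {\rm Th}(Y)\,R\,{\rm Th}(Z).$$
Finally, $Y\mapsto{\rm Th}(Y)$ is Borel. Indeed, the suprema and infima in a sentence can be taken over a dense sequence in the unit ball, selected in a Borel way. ∎

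The next proposition gives the easier direction of the main theorem. It combines the ultrapower method of [HM] with the use of almost maximal derivatives, as in [P] and [BJLPS].

**Proposition 2.2:** *If $Y$ and $Z$ are superreflexive and coarsely equivalent, then $Y\simeq_{\rm ult}Z$.*

*Proof.* By Enflo's renorming theorem we may assume that both spaces are uniformly convex. If $f$ is a coarse equivalence, the ultraproduct of the maps $x\mapsto f(nx)/n$ is a bi-Lipschitz bijection between ultrapowers. Let $K$ bound its two Lipschitz constants.

Consider triples $(A,B,g)$, where $A$ and $B$ are elementary extensions of $Y$ and $Z$, and $g:A\to B$ is a bijection with $g(0)=0$ such that $g$ and $g^{-1}$ are $K$-Lipschitz. Put
$$\Gamma(g)=\{(v,w): g(x+tv)=g(x)+tw\ \text{ for all }x\in A,\ t\in\mathbb R\}.$$
This is the graph of a linear isomorphism between subspaces of $A$ and $B$, with $\|v\|/K\le\|w\|\le K\|v\|$. Say that $(A',B',g')$ *extends* $(A,B,g)$ if the spaces are elementary extensions and $\Gamma(g)\subset\Gamma(g')$.

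We claim that each $v\in A\setminus\{0\}$ lies in the domain of $\Gamma(g')$ for some extension. Let
$$\lambda=\sup_{x\in A,\ t>0}\|g(x+tv)-g(x)\|/t .$$
By (F4) there are unit functionals $w_n^*$ and points $x_n$ such that $w_n^*\circ g$ has a Fréchet derivative $d_n$ at $x_n$, with $d_n(v)\to\lambda$. Choose $r_n>0$ so small that
$$g_n(u)=\bigl(g(x_n+r_nu)-g(x_n)\bigr)/r_n$$
satisfies $|w_n^*g_n(u)-d_n(u)|\le1/n$ for $\|u\|\le n$.

Let $g'$ and $w^*$ be the ultraproducts of the $g_n$ and the $w_n^*$ along a free ultrafilter. Since $\Gamma(g_n)=\Gamma(g)$, this gives an extension. For all $u$ and $t$,
$$w^*\bigl(g'(u+tv)-g'(u)\bigr)=\lambda t,\qquad \|g'(u+tv)-g'(u)\|\le\lambda|t| .$$
By strict convexity, $g'(u+tv)-g'(u)=tw$, where $w$ is the unique vector with $w^*(w)=\|w\|=\lambda$. This proves the claim. The same argument applies to $g^{-1}$.

By iteration we can treat any finite set of vectors of $A$ and $B$. An ultraproduct over these finite sets gives an extension in which the domain of $\Gamma(g')$ contains $A$ and its range contains $B$. Repeat this countably many times. The completed unions of the two chains are isomorphic, and they have the theories of $Y$ and $Z$. We conclude as in Proposition 2.1. ∎

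## 3. Uniform homeomorphism between subspaces of $\ell_p$-sums

Fix $1<p<\infty$, superreflexive subspaces $Y\subset E$ and $Z\subset F$ of $\ell_p$-sums, and an isomorphism $\Theta:Y_{\mathcal U}\to Z_{\mathcal U}$. We shall build a uniform homeomorphism from $Y$ onto $Z$. Constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $\|\Theta\|$ and $\|\Theta^{-1}\|$.

Let $Y_\infty\subset Y_{\mathcal U}$ consist of the classes of weakly null families. Since $E$ is an $\ell_p$-sum,
$$Y_{\mathcal U}=Y\oplus_pY_\infty$$
isometrically. Define $Z_\infty$ in the same way.

By (F3), choose a separable $1$-complemented subspace of $Y_{\mathcal U}$ containing $Y$ and $\Theta^{-1}Z$. It has the form $Y\oplus A$ with $A\subset Y_\infty$, and
$$\Theta(Y\oplus A)=Z\oplus B$$
with $B\subset Z_\infty$. There is a projection $\Pi:Y_{\mathcal U}\to A$ of norm $O(1)$ which vanishes on $Y$. There is a similar projection onto $B$.

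The plan is to replace $A$ and $B$ by spaces $V$ and $V'$ which resemble $\ell_p$-sums, and then to show that $Y$ absorbs $V$ and $Z$ absorbs $V'$.

Let $\mathcal C$ be $C[0,1]$, renormed to have a bimonotone basis. Put $G=E\oplus\mathcal C\oplus F\oplus\mathcal C$ with the maximum norm. It has a bimonotone decomposition whose $i$th term is the sum of the four $i$th terms. Embed $A$ in the first copy of $\mathcal C$ and $B$ in the second, and let
$$M=\{(x,\Theta x):x\in Y\oplus A\}\subset G .$$

**Lemma 3.1:** *There are integers $0=n_0<n_1<\cdots$, operators $T_k\in{\rm conv}\{P_i:n_{k-1}<i\le n_k\}$, increasing finite-dimensional spaces $H_k\supset P_{n_k}G$, homogeneous Lipschitz maps*
$$\psi_k:P_{n_k}G\to A\cap H_k,\qquad \psi_k':P_{n_k}G\to B\cap H_k,$$
*increasing numbers $\Lambda_k\ge k+1$, and positive numbers $\varepsilon_k$ and $\delta_k=k\varepsilon_k$, such that:*

1. *${\rm dist}(T_kx,N)\le\varepsilon_k\|x\|$ for $x\in N$, where $N$ is any of $M,A,B$;*
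2. *$\|u-T_ku\|\le2^{-k}\|u\|$ for $u\in H_{k-1}$;*
3. *$\|\psi_kg-g\|\le{\rm dist}(g,A)+\varepsilon_k\|g\|$, and likewise for $\psi_k'$ and $B$;*
4. *$\psi_l$ and $\psi_l'$ are $\Lambda_k$-Lipschitz for $l<k$;*
5. *$\delta_k\le\Lambda_k^{-k^2}$ and $\delta_{k+1}\le\delta_k/10$.*

*Proof.* Start with $H_0=\{0\}$. At step $k$ choose first $\Lambda_k$ and then $\varepsilon_k$.

Each $N$ is reflexive. The compact operators $N\to G/N$ induced by the $P_i$ define bounded continuous functions on the product of the unit balls of $N$ and $N^\perp$, with the weak and weak\* topologies. These functions tend to zero pointwise, so the operators tend to zero weakly. Mazur's theorem, applied to the three sequences together, gives $T_k$ satisfying (1) and (2).

To define $\psi_k$, take a fine finite net in the unit sphere of $P_{n_k}G$, and choose an almost nearest point of $A$ for each element of the net. Combine these points by a Lipschitz partition of unity, take the odd part, and extend homogeneously. Do the same for $B$. Finally let $H_k$ be spanned by $H_{k-1}$, $P_{n_k}G$ and the two ranges. ∎

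Note that $T_kT_l=T_lT_k=T_k$ for $k<l$. For $n\ge1$, put $T_k^n=T_k$ if $k\ge n$ and $T_k^n=0$ otherwise. Define
$$D_k^n=T_k^n-T_{k-1}^n,\qquad \|g\|_n=\Bigl(\sum_{k\ge n}\|D_k^ng\|^p\Bigr)^{1/p}.$$
This makes sense for every formal series $g$ in the decomposition of $G$. The norms $\|\cdot\|_n$ and $\|\cdot\|_{n+1}$ are $3$-equivalent, so they are all finite on the same Banach space $G^\flat$.

On $E$ and on $F$, each $\|\cdot\|_n$ is $2$-equivalent to the original norm. Indeed, the $D_k^n$ are nonnegative multipliers with sum $1$, and at most two are nonzero at any coordinate. We also have
$$\|T_kg\|\le k\|g\|_n,\qquad\text{and}\qquad \|u\|_n\lesssim k\|u\|\quad(u\in H_k),\tag{3.1}$$
the second by Lemma 3.1(2). Since $D_k^nD_l^n=0$ for $|k-l|\ge2$,
$$\Bigl\|\sum_{k\ge n}(T_{k+1}^n-T_{k-2}^n)g_k\Bigr\|_n\lesssim\Bigl(\sum_{k\ge n}\|g_k\|^p\Bigr)^{1/p}.\tag{3.2}$$
When $g_k=D_k^ng$, the series in (3.2) converges to $g$.

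Let $V$ and $V'$ be the closures in $G^\flat$ of $A\cap G^\flat$ and $B\cap G^\flat$. From now on $n\ge n_*$, where $n_*$ is a sufficiently large fixed integer.

**Lemma 3.2:** *For $v\in V$ we have ${\rm dist}(T_kv,A)\le3\delta_k\|v\|_n$, and likewise for $V'$ and $B$. Moreover $\Theta$ induces an isomorphism $\Phi:V\oplus Y\to V'\oplus Z$ such that $\Phi$ and $\Phi^{-1}$ have norm $O(1)$ for every one of the norms $\|\cdot\|_n$.*

*Proof.* Let $N$ be $M$, $A$ or $B$, and let $x\in N$. Put
$$d_k={\rm dist}(T_kx,N),\qquad |x|=\sup_l\|T_lx\|/l .$$
Write $T_kx=T_kT_{k+1}x$, and replace $T_{k+1}x$ by a nearest point of $N$. This gives
$$d_k\le\varepsilon_k(\|T_{k+1}x\|+d_{k+1})+d_{k+1}\le2\delta_k|x|+2d_{k+1}.$$
Since $2^ld_l\to0$, iteration yields $d_k\le3\delta_k|x|$. By (3.1), $|x|\le\|x\|_n$. The first assertion follows by continuity.

Now let $m=(x,\Theta x)\in M$. Then
$$\|D_k^n\Theta x\|\lesssim\|D_k^nx\|+{\rm dist}(D_k^nm,M),$$
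and so $\|\Theta x\|_n\lesssim\|x\|_n+\delta_n|m|$. The number $|m|$ is finite and at most $\max(\|x\|_n,\|\Theta x\|_n)$. For $n_*$ large we obtain $\|\Theta x\|_n\lesssim\|x\|_n$. The reverse inequality is symmetric, and we pass to closures. ∎

The next lemma uses the position of $A$ inside $Y_\infty$.

**Lemma 3.3:** *There are operators $J_{n,k}:A\cap H_k\to Y$ and $R_{n,k}:Y\to G$, for $k\ge n\ge n_*$, such that:*

1. *$\|\sum J_{n,k}a_{n,k}\|\lesssim(\sum\|a_{n,k}\|^p)^{1/p}$ and $(\sum\|R_{n,k}y\|^p)^{1/p}\lesssim\|y\|$, the sums being over all pairs;*
2. *$R_{n,k}J_{n',k'}=0$ when $(n,k)\ne(n',k')$;*
3. *$\|R_{n,k}J_{n,k}a-T_{k+2}a\|\le\varepsilon_k\|a\|$;*
4. *${\rm dist}(T_lR_{n,k}y,A)\lesssim\varepsilon_l\|y\|$ for $l\le k+1$.*

*Proof.* Enumerate the pairs. Fix $K=O(1)$ larger than the norms of $\Pi:Y_{\mathcal U}\to G$ and of the inclusion $A\to Y_\infty$. Suppose finitely many operators have been chosen. They combine into finite-rank operators $J$ and $R$, from and into finite $\ell_p$-sums. Assume that both have norm less than $K$.

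For the next pair $(n,k)$, represent the inclusion $A\cap H_k\to Y_\infty$ by a family of operators $(J^i)$. By (F1), represent $T_{k+2}\Pi$ by a family $R^i:Y\to P_{n_{k+2}}G$. Along $\mathcal U$, the first family tends to zero weakly and the second tends to zero pointwise.

Let $Q$ be a finite-rank projection on $Y$ with $QJ=J$ and $RQ=R$. Replace $J^i$ by $(1-Q)J^i$ and $R^i$ by $R^i(1-Q)$. This does not change the ultraproducts, and it ensures (2).

The ultraproducts of the enlarged operators $(J,J^i)$ and $(R,R^i)$ are diagonal with respect to $Y\oplus_pY_\infty$. So they have norm less than $K$. The ultraproducts also satisfy (3) with error zero, and they satisfy (4) by Lemma 3.1(1). These are finitely many conditions on operator norms, so a suitable index $i$ continues the induction. ∎

We need a name for the nonlinear maps that will occur. Call a family of homogeneous maps $f_n$ *tame* if there is a constant $C$ such that, for all $N\ge n$,
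$$\|f_nx\|\le C\|x\|,\qquad \|f_n(x+x')-f_nx-f_nx'\|\le C\delta_n(\|x\|+\|x'\|),\tag{3.3}$$
$$\|f_nx-f_nx'\|\le\Lambda_N^C\bigl(\|x-x'\|+\delta_N(\|x\|+\|x'\|)\bigr).\tag{3.4}$$
In the estimates for $f_n$, the spaces $V$ and $G^\flat$ carry the norm $\|\cdot\|_n$.

Sums and compositions of two tame families are tame. By (3.4) and Lemma 3.1(5), each $f_n$ is uniformly continuous on bounded sets. By (3.3) alone,
$$\|f_nx-f_nx'\|\lesssim\|x-x'\|+\delta_n(\|x\|+\|x'\|).\tag{3.5}$$

Here is a criterion for tameness. Suppose that $f_n=L_n+\sum_{k\ge n}r_{n,k}$, where the $L_n$ are linear with norm $O(1)$, and the $r_{n,k}$ are homogeneous with
$$\|r_{n,k}x\|\lesssim\delta_k\|x\|,\qquad {\rm Lip}(r_{n,k})\lesssim\Lambda_{k+1}^2 .$$
Then $(f_n)$ is tame. For (3.4), use the Lipschitz bound when $k<N$ and the size bound when $k\ge N$.

**Lemma 3.4:** *There are tame families $j_n:V\to Y$ and $q_n:Y\to V$ such that:*

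1. *$\|q_nj_nv-v\|_n\lesssim\delta_n\|v\|_n$;*
2. *$\|\sum_nj_nv_n\|\lesssim(\sum_n\|v_n\|_n^p)^{1/p}$ and $(\sum_n\|q_ny\|_n^p)^{1/p}\lesssim\|y\|$;*
3. *$q_n(y+y')=q_ny$ whenever $y'$ is in the closed linear span of the ranges of the $j_m$, $m\ne n$.*

*Proof.* Put $\phi_k^n=\psi_kT_k$ for $k\ge n$, and $\phi_k^n=0$ otherwise. Define
$$j_nv=\sum_{k\ge n}J_{n,k}(\phi_k^n-\phi_{k-1}^n)v,\qquad q_ny=\sum_{k\ge n}(\phi_{k+1}^n-\phi_{k-2}^n)R_{n,k}y .$$
Let $\rho_k=\psi_kT_k-T_k$. It takes values in $H_k$.

For $v\in V$, Lemmas 3.1(3) and 3.2, together with (3.1), give $\|\rho_kv\|\le4\delta_k\|v\|_n$. So the map
$$v\mapsto\bigl((\phi_k^n-\phi_{k-1}^n)v\bigr)_k\in\ell_p(G)$$
satisfies the criterion, with linear part $v\mapsto(D_k^nv)_k$. By Lemma 3.3(1), $(j_n)$ is tame and the first half of (2) holds.

By Lemma 3.3(4) and (3.1), we have $\|\rho_lR_{n,k}y\|_n\lesssim\delta_l\|y\|$ for $l\le k+1$. So $q_n:Y\to G^\flat$ satisfies the criterion, with linear part
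$$L_ny=\sum_{k\ge n}(T_{k+1}^n-T_{k-2}^n)R_{n,k}y .$$
The operator $L_n$ is bounded by (3.2), which also gives the second half of (2). Each term of $q_ny$ lies in some $A\cap H_l$, so $q_ny\in V$.

Property (3) follows from Lemma 3.3(2). Finally, Lemma 3.3(2) and (3) give
$$\sum_k\|R_{n,k}j_nv-D_k^nv\|\lesssim\delta_n\|v\|_n .$$
Hence $\|L_nj_nv-v\|_n\lesssim\delta_n\|v\|_n$ by (3.2), and (1) follows. ∎

Thus $Y$ contains a sequence of approximate copies of $V$. We now insert a new vector into the $n$th copy, and move the content of each copy to the next one. The errors decrease so quickly that the resulting map is exactly bijective. For $x=(v,y)\in V\oplus Y$, write $\|x\|_n=\|v\|_n+\|y\|$.

**Proposition 3.5:** *There are homogeneous bijections $h_t:V\oplus Y\to Y$, for real $t\ge n_*$, with the following properties. The maps $(t,x)\mapsto h_t^{\pm1}x$ are uniformly continuous on bounded sets. For $t,t'\in[n,n+1]$, with the norm $\|\cdot\|_n$ on $V\oplus Y$,*
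$$\|h_t^{\pm1}x-h_{t'}^{\pm1}x'\|\lesssim\|x-x'\|+(|t-t'|+\delta_n)(\|x\|+\|x'\|).\tag{3.6}$$

*Proof.* For $0\le s\le1$, let $\sigma_{n,s}$ be the bijection of $V\oplus Y$ obtained by applying, in this order,
$$(v,y)\mapsto(v,y+sj_nv),\qquad(v,y)\mapsto(v-sq_ny,y),\qquad(v,y)\mapsto(v,y+sj_nv).$$
These maps and their inverses are tame, uniformly in $s$. Put $\sigma_n=\sigma_{n,1}$.

*Definition at integers.* Given $x=(v,y)$, put $v_n=v$ and
$$v_{k+1}=v_k-q_k(y+j_kv_k)\qquad(k\ge n).$$
By (3.3) and Lemma 3.4(1),
$$\|v_{k+1}+q_ky\|_k\lesssim\delta_k(\|v_k\|_k+\|y\|).$$
For $n_*$ large, induction gives $\|v_k\|_k\lesssim\|x\|_n$. Therefore
$$\|v_{k+1}+q_ky\|_k\lesssim\delta_k\|x\|_n.\tag{3.7}$$
By Lemma 3.4(2) we may define
$$h_nx=y+\sum_{k\ge n}(j_kv_k+j_kv_{k+1}),$$
and $\|h_nx\|\lesssim\|x\|_n$. Lemma 3.4(3) gives the exact identity
$$h_n=h_{n+1}\circ\sigma_n .\tag{3.8}$$

By (3.5) and (3.7), $h_nx$ differs by $O(\delta_n\|x\|_n)$ from
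$$y+j_nv-\sum_{k\ge n}(j_k+j_{k+1})q_ky .$$
The $k$th term here is additive up to an error $O(\delta_k)$, and $\sum_{k\ge n}\delta_k\le2\delta_n$. So $h_n$ satisfies (3.3), and hence (3.5).

*An approximate inverse.* For the same reasons, the map
$$g_nz=\Bigl(q_nz,\ z-\sum_{k\ge n}(j_kq_kz+j_kq_{k+1}z)\Bigr)$$
satisfies (3.3) and (3.5).

If $z=h_nx$, then
$$q_kz=q_k(y+j_kv_k+j_kv_{k+1})=v_k+O(\delta_k\|x\|_n).$$
Conversely, if $x=(v,y)=g_nz$, then $q_ky=-q_{k+1}z+O(\delta_k\|z\|)$. By (3.7), this gives $v_{k+1}=q_{k+1}z+O(\delta_k\|z\|)$. Summing the errors in each case, we get
$$\|g_nh_nx-x\|_n\lesssim\delta_n\|x\|_n,\qquad\|h_ng_nz-z\|\lesssim\delta_n\|z\| .\tag{3.9}$$
For $n_*$ large it follows that $\|x\|_n\lesssim\|h_nx\|$, and that
$$\|x-x'\|_n\lesssim\|h_nx-h_nx'\|+\delta_n(\|h_nx\|+\|h_nx'\|).\tag{3.10}$$

*Exact invertibility.* For $N>n$, (3.8) gives
$$h_n=h_N\circ\sigma_{N-1}\circ\cdots\circ\sigma_n .$$
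The intermediate points $x_k=\sigma_{k-1}\cdots\sigma_nx$ satisfy $h_kx_k=h_nx$. So $\|x_k\|_k\lesssim\|h_nx\|$, with a constant independent of $k$. The maps $\sigma_k$ are uniformly continuous on bounded sets, and $h_N$ satisfies (3.5) with error $\delta_N\to0$. Hence $h_n$ is uniformly continuous on bounded sets.

Suppose now that $\|h_nx\|,\|h_nx'\|\le1$. Apply (3.10) to $x_N,x_N'$ at level $N$. Then apply (3.4), with this same $N$, to $\sigma_{N-1}^{-1},\dots,\sigma_n^{-1}$ in turn. Each step, including the change of norm, costs a fixed power of $\Lambda_N$. Thus, for some constant $C$,
$$\|x-x'\|_n\le\Lambda_N^{CN}\bigl(\|h_nx-h_nx'\|+\delta_N\bigr).$$
By Lemma 3.1(5), $\Lambda_N^{CN}\delta_N\to0$. So $h_n$ is injective, and its inverse is uniformly continuous on bounded subsets of the range. In particular the range is closed. By (3.8) the range does not depend on $n$, so by (3.9) it is dense. Hence $h_n$ is a bijection.

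*Interpolation.* Put $h_{n+s}=h_{n+1}\circ\sigma_{n,1-s}$ for $0\le s\le1$. By (3.8) this agrees with the definition at the integers. The maps $\sigma_{n,s}^{\pm1}$ are jointly uniformly continuous in $(s,x)$ on bounded sets. By (3.5) they satisfy (3.6) with $s$ in place of $t$. The conclusion follows from (3.5) and (3.10) for $h_{n+1}$. ∎

**Theorem 3.6:** *Let $1<p<\infty$, and let $Y$ and $Z$ be superreflexive subspaces of $\ell_p$-sums, for instance any two subspaces of $\ell_p$. The following are equivalent:*

1. *$Y$ and $Z$ are uniformly homeomorphic;*
2. *$Y$ and $Z$ are coarsely equivalent;*
3. *$Y\simeq_{\rm ult}Z$.*

*Proof.* Condition (1) implies (2), and (2) implies (3) by Proposition 2.2.

Assume (3). Proposition 3.5 gives maps $h_t:V\oplus Y\to Y$, and by symmetry maps $h_t':V'\oplus Z\to Z$. Put
$$f_t=h_t'\circ\Phi\circ h_t^{-1}:Y\to Z .$$
By Lemma 3.2, the homogeneous bijections $f_t$ and their inverses satisfy (3.6). In particular $\|f_ty\|$ is comparable to $\|y\|$, uniformly in $t$. These maps are also jointly uniformly continuous on bounded sets.

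Define $f(0)=0$ and
$$f(y)=\|y\|\,\frac{f_ty}{\|f_ty\|},\qquad t=n_*+\log(1+\|y\|).$$
This map preserves norms. Its inverse is given by the same formula with $f_t^{-1}$ in place of $f_t$. Both $f$ and $f^{-1}$ are uniformly continuous on bounded sets.

Let $\|y\|=r$ be large and $\|y-y'\|\le1$. The corresponding parameters satisfy $|t-t'|\lesssim\|y-y'\|/r$. Since $\delta_n\lesssim10^{-n}$, (3.6) gives
$$\|f(y)-f(y')\|\lesssim\|y-y'\|+r\,10^{-\log r}.$$
The last term tends to zero as $r\to\infty$. So $f$ is uniformly continuous, and the same argument applies to $f^{-1}$. ∎

**Corollary 3.7:** *For $1<p<\infty$, uniform homeomorphism between subspaces of $\ell_p$ is Borel reducible to $E_{K_\sigma}$, and so is a Borel relation. For $1<p<2$ it is Borel bireducible with $E_{K_\sigma}$.*

*Proof.* The upper bound follows from Theorem 3.6 and Proposition 2.1. For $1<p<2$, Theorem 2.6 of [FG] reduces $E_{K_\sigma}$ to isomorphism between subspaces of $\ell_p$ which are isomorphic to $\ell_p$-sums. On these spaces isomorphism and uniform homeomorphism coincide, by Theorem 3.6 and Theorem 4.4 below. The proof of Theorem 4.4 does not use this corollary. ∎

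## 4. Isomorphism between $c_0$-sums and between $\ell_p$-sums

Apart from $E,F,Y,Z$, the letters used in Section 3 now receive new meanings. The first lemma is known, and we recall its proof.

**Lemma 4.1:** *Let $1<p<\infty$. A subspace $Y$ of an $\ell_p$-sum which has the approximation property is isomorphic to a complemented subspace of an $\ell_p$-sum.*

*Proof.* Since $Y$ is reflexive, Grothendieck's theorem gives finite-rank contractions on $Y$ which converge strongly to the identity. Their differences with the $P_i|_Y$ are weakly null, as in Lemma 3.1. Passing to successive convex combinations, we get finite-rank operators $U_k$ on $Y$ and convex combinations $T_k$ of the $P_i$ such that $\sum\|U_k-T_k|_Y\|$ is as small as we wish. Put $U_k=0$ for $k\le0$. The operators
$$y\mapsto((U_k-U_{k-1})y)_k,\qquad(y_k)\mapsto\sum(U_{k+1}-U_{k-2})y_k$$
are bounded between $Y$ and the $\ell_p$-sum of the spaces $(U_k-U_{k-1})Y$. Their composition is close to the identity of $Y$. ∎

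Fix $1<p\le\infty$, two $\ell_p$-sums $E$ and $F$, and infinite-dimensional subspaces $Y\subset E$ and $Z\subset F$ which are the ranges of projections $Q$ and $Q'$. When $p=\infty$, assume that $Y=E$ and $Z=F$. Operators defined on $Y$ or $Z$ are extended by means of these projections and viewed as matrices. The *corners* of a matrix $X$ are the matrices $P_mXP_m$. Both decompositions are shrinking.

Call $X$ *$Y$-asymptotic* if there is a constant $K$ with the following property. Each corner of $X$ is a limit of products $b_nc_n$ which factor through $Y$, where $\|b_n\|,\|c_n\|\le K$ and $c_n\to0$ in the weak operator topology. We may pass to a subsequence and subtract the pointwise limit of the $b_n$. So, after doubling $K$, we may also assume that $b_n\to0$ pointwise.

We shall work from the following hypothesis.

**(L)** *There are bounded sequences of operators $T_n:Y\to Z$ and $S_n:Z\to Y$ such that $S_nT_n\to1_Y$ and $T_nS_n\to1_Z$ entrywise.*

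**Lemma 4.2:** *If (L) holds, there are operators $T:Y\to Z$ and $S:Z\to Y$ such that $1-ST$ and $1-TS$ are each both $Y$-asymptotic and $Z$-asymptotic.*

*Proof.* Passing to a subsequence, let $T$ and $S$ be the entrywise limits of $T_n$ and $S_n$. For $p<\infty$ these are operators between $Y$ and $Z$. For $p=\infty$ they are weak\* continuous operators between the biduals. In both cases
$$P_m(1-ST)P_m=\lim_{n'}\lim_n\,(P_mS_n)\bigl((T_n-T_{n'})P_m\bigr).$$
So $1-ST$ is $Z$-asymptotic. Similarly $1-TS$ is $Y$-asymptotic.

The two notions coincide. Indeed, let $b_nc_n$ be a factorization through $Z$ as in the definition. If $k(n)$ grows fast enough, then $(b_nT_{k(n)})(S_{k(n)}c_n)$ has the same limit. Moreover $S_{k(n)}c_n\to0$ weakly, because $Sc_n\to0$ entrywise. The converse is symmetric. This finishes the proof for $p<\infty$.

For $p=\infty$ we must modify $T$ and $S$ so that they act on the $c_0$-sums. Let $X$ range over $T$, $S$, $1-ST$ and $1-TS$. For fixed $m$ we have $\|P_mX(1-P_i)\|\to0$. So after a common blocking, the entry $X_{mk}$ in row $m$ and column $k$ has nuclear norm at most $4^{-k}$ whenever $k\ge m+2$. Put
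$$X^\natural=(2^{k-m}X_{mk})_{m,k}.$$
Then $X^\natural$ is the sum of a nuclear operator and of $\sum_{d\le1}2^dX^{(d)}$, where $X^{(d)}$ is the diagonal $k-m=d$ of $X$. Hence $X^\natural$ is a bounded operator between the $c_0$-sums. Multiplying matrices gives
$$1-S^\natural T^\natural=(1-ST)^\natural,\qquad 1-T^\natural S^\natural=(1-TS)^\natural .$$

It remains to see that $X^\natural$ is asymptotic when $X$ is. An absolutely convex combination of uniformly asymptotic matrices is asymptotic. To see this, take the maps $c$ with almost disjoint ranges and negligible cross products, add them, and put the coefficients on the maps $b$. Rank-one contractions are uniformly asymptotic. Each $X^{(d)}$ is an average of matrices obtained from $X$ by changing the signs of rows and columns. So $T^\natural$ and $S^\natural$ are as required. ∎

Let $L=(Z\oplus Y\oplus Z\oplus Y\oplus\cdots)_p$. In the next lemma and in the theorem, $\varepsilon>0$ is arbitrary. All operators have norms bounded independently of $\varepsilon$, and $X\approx X'$ means $\|X-X'\|=O(\varepsilon)$.

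**Lemma 4.3:** *If (L) holds, there are operators $T_1:Y\to Z$, $S_1:Z\to Y$, $C_1:L\to Y$ and $B_1:Y\to L$ with the following property. Put*
$$A=1-S_1T_1,\qquad A'=1-T_1S_1,\qquad D=A'\oplus A\oplus A'\oplus\cdots .$$
*Then*
$$B_1C_1\approx D^2,\qquad AC_1\approx0,\qquad B_1A\approx0 .$$

*Proof.* Take $T$ and $S$ from Lemma 4.2. Put $A_0=1-ST$, $A_0'=1-TS$ and $D_0=A_0'\oplus A_0\oplus\cdots$.

After a blocking, $A_0$ and $A_0'$ are within $\varepsilon$ of their tridiagonal parts. So $D_0\approx\sum_w\iota_wX_w\pi_w$, where the $X_w$, $w\in\mathbb N$, are entries of $A_0$ or $A_0'$. Here $\pi_w$ and $\iota_w$ are projections onto, and inclusions of, finite-dimensional summands of $(F\oplus E\oplus\cdots)_p$. Each summand occurs at most three times among the $\pi_w$, and at most three times among the $\iota_w$.

We make a gliding hump construction. At step $w$ choose, in this order:

- an integer $l_w$, beyond all earlier choices;
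- an approximate factorization $b_wc_w$ of $X_w$ through $Y$;
- an integer $r_w>l_w$, and put $e_w=P_{r_w}-P_{l_w}$;
- an approximate factorization $B_wC_w$ of $e_wA_0e_w$ through $Z$, with $C_w=C_we_w$ and $B_w=e_wB_w$.

The factorizations are taken far out in the sequences supplied by Lemma 4.2. Let $X$ be a finite-rank operator fixed earlier. Then $Xc_w$, $XC_w$, $b_wX$ and $B_wX$ can be made as small as we like, and so can $Xe_w$ and $e_wX$ when $X$ is fixed before $l_w$. We also arrange that $e_w$ almost fixes $c_w$ and $A_0c_w$ from the left, and almost fixes $b_w$ and $b_wA_0$ from the right. All errors are chosen with total sum less than $\varepsilon$.

Put
$$e=\sum e_w,\qquad C_0=\sum c_w\pi_w,\qquad B_0=\sum\iota_wb_w,\qquad C=\sum C_w,\qquad B=\sum B_w .$$
Restricting and projecting, regard these as operators $C_0:L\to Y$, $B_0:Y\to L$, $C:Y\to Z$ and $B:Z\to Y$. Their terms are almost disjointly supported, so their norms are bounded independently of $\varepsilon$. The choices above give
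$$B_0C_0\approx D_0,\qquad BC\approx QeA_0e,\qquad BCC_0\approx A_0C_0,\qquad B_0BC\approx B_0A_0,$$
$$BTC_0\approx0,\qquad B_0SC\approx0,\qquad CSC\approx0,\qquad BTB\approx0 .$$
For the second line, consider the products $B_wTc_{w'}$, $b_wSC_{w'}$, $e_wSC_{w'}$ and $B_wTe_{w'}$. Each is made small when the later of its two outer factors is chosen, also when $w=w'$.

Define
$$T_1=(T+C)(1-BT),\qquad S_1=(1-SC)(S+B).$$
We have $T_1C_0\approx(T+C)C_0$ and $(S+B)(T+C)C_0\approx(1+SC)C_0$. Hence $S_1T_1C_0\approx C_0$. In the same way,
$$B_0S_1T_1\approx B_0(1+BT)(1-BT)\approx B_0 .$$
So $AC_0\approx0$ and $B_0A\approx0$.

Now compute modulo $O(\varepsilon)$ and modulo terms containing a factor $A_0$ or $A_0'$. Then $S$ and $T$ are inverse to each other. The operators $c=SC$ and $b=BT$ satisfy $c^2=b^2=bc=0$. Therefore
$$S_1T_1=(1-c)(1+b)(1+c)(1-b)=1-cb,$$
$$T_1S_1=T(1+c)(1-b)(1-c)(1+b)S=T(1-cb)S,$$
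and $(cb)^2=0$.

Thus, up to $O(\varepsilon)$, each of $A^2$ and $A'^2$ is a sum of a fixed number of bounded two-sided multiples of $A_0$ and $A_0'$. Since $D_0$ contains infinitely many copies of both, $D^2\approx XD_0X'$ for some bounded operators $X,X'$ on $L$. Take $B_1=XB_0$ and $C_1=C_0X'$ (these are now the operators of the statement, not terms of the sums above). ∎

**Theorem 4.4:** *Suppose that one of the following holds:*

1. *$1\le p\le\infty$, and $Y$ and $Z$ are $\ell_p$-sums;*
2. *$1<p<\infty$, and $Y$ and $Z$ are subspaces of $\ell_p$-sums and have the approximation property.*

*If $Y\simeq_{\rm ult}Z$, then $Y\simeq Z$.*

*Proof.* We may assume that the spaces are infinite-dimensional. By Lemma 4.1 we may assume that they are the ranges of projections $Q,Q'$ on $\ell_p$-sums $E,F$. In case (1), $Q$ and $Q'$ are the identities.

*Verification of (L).* Using the projections, extend an isomorphism $Y_{\mathcal U}\to Z_{\mathcal U}$ and its inverse to operators $t:E_{\mathcal U}\to F_{\mathcal U}$ and $s:F_{\mathcal U}\to E_{\mathcal U}$. The operators
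$$t_n=t-(1-P_n)t(1-P_n),\qquad s_n=s-(1-P_n)s(1-P_n)$$
are uniformly bounded and have finite rank.

For fixed $m$, both $(1-P_n)QP_m$ and $P_mQ(1-P_n)$ tend to zero in norm. Hence
$$P_mQs_nQ't_nQP_m\longrightarrow P_mQP_m,$$
and symmetrically for $Q'$. For $m\le n$, these products depend only on the restrictions of $t_n$ and $s_n$ to finite-dimensional spaces. By (F1) we may replace $t_n$ and $s_n$ by ultraproducts of operators without changing the products. Choosing a suitable index and compressing by $Q$ and $Q'$ gives (L).

If $p=1$, truncate the operators in (L) to sufficiently large corners and transpose them. This gives (L) for the $c_0$-sums whose duals are $Y$ and $Z$. So it is enough to deduce $Y\simeq Z$ from (L) when $1<p\le\infty$.

*A stable isomorphism.* Take the operators of Lemma 4.3. Write $T=T_1$ and $S=S_1(1+A')$. Then
$$ST=1-A^2,\qquad TS=1-A'^2,\qquad TA=A'T,\qquad SA'=AS .$$
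Direct multiplication shows that the following operator $u:Y\oplus Z\to Z\oplus Y$ has the stated inverse:
$$u=\begin{pmatrix}T&A'^2\\-A^2&S(1+A'^2)\end{pmatrix},\qquad u^{-1}=\begin{pmatrix}S(1+A'^2)&-A^2\\A'^2&T\end{pmatrix}.$$

On $Y\oplus L=Y\oplus Z\oplus Y\oplus\cdots$, apply $u$ to the pairs of coordinates $(1,2),(3,4),\dots$. Then apply $u$ to the pairs $(2,3),(4,5),\dots$. The result is an isomorphism $U:Y\oplus L\to Z\oplus L$.

Put $\hat T=T\oplus1_L$ and $\hat S=S\oplus1_L$. Let $\Delta$ denote $A\oplus D$ on $Y\oplus L$, and $A'\oplus D$ on $Z\oplus L$. Every entry of $U-\hat T$ and of $U^{-1}-\hat S$ is a multiple of $A^2$ or $A'^2$, and $\Delta$ intertwines all the matrices involved. So there are bounded operators $W,W'$ with
$$U=\hat T+\Delta W\Delta,\qquad U^{-1}=\hat S+\Delta W'\Delta .$$
Let $\kappa$ be the projection of $Y\oplus L$ onto $Y$. Since $\hat S\hat T=1-\Delta\kappa\Delta$, the identity $U^{-1}U=1$ says that
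$$\Delta N\Delta=0,\qquad\text{where }N=-\kappa+\hat SW+W'\hat T+W'\Delta^2W .\tag{4.1}$$

*Removing $L$.* Define
$$\iota(y,l)=Ay+C_1l,\qquad\pi y=(Ay,B_1y),$$
$$\iota'(z,l)=A'z+TC_1l,\qquad\pi'z=(A'z,B_1Sz).$$
By Lemma 4.3,
$$\pi\iota\approx\Delta^2,\quad\pi'\iota'\approx\Delta^2,\quad T\iota=\iota'\hat T,\quad S\iota'\approx\iota\hat S,\quad\pi'T\approx\hat T\pi,\quad\pi S=\hat S\pi' .$$
Put
$$T_2=T+\iota'W\pi:Y\to Z,\qquad S_2=S+\iota W'\pi':Z\to Y .$$
Since $ST=1-\iota\kappa\pi$, these relations give $S_2T_2\approx1+\iota N\pi$. By (4.1),
$$(\iota N\pi)^3\approx\iota N\Delta^2N\Delta^2N\pi=0 .$$
For small $\varepsilon$ we therefore have $\|(S_2T_2-1)^3\|<1$, so $S_2T_2$ is invertible. The same computation with $UU^{-1}=1$ shows that $T_2S_2$ is invertible. Hence $T_2$ is an isomorphism. ∎

**Corollary 4.5:** *Fix $p$. On either class of Theorem 4.4, isomorphism is Borel reducible to $E_{K_\sigma}$. It is Borel bireducible with $E_{K_\sigma}$ on each of the following classes:*

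1. *subspaces of $c_0$ isomorphic to $c_0$-sums;*
2. *subspaces of $\ell_1$ isomorphic to $\ell_1$-sums;*
3. *subspaces of $\ell_p$ with the approximation property, for $1<p<2$.*

*Proof.* For the upper bound, restrict the Borel map of Proposition 2.1 and apply Theorem 4.4. For the lower bounds, Theorems 2.6 and 3.3 of [FG] give reductions of $E_{K_\sigma}$ to isomorphism whose values lie in these classes. ∎

## 5. Concluding remarks and open problems

**Remark 5.1:** For $1<p<\infty$, Kalton [K2] proved that a Banach space coarsely equivalent to a subspace of $\ell_p$ embeds linearly in $\ell_p$. So Theorem 3.6 describes the whole uniform homeomorphism class of a subspace $Y$ of $\ell_p$. It consists of the spaces $Z$ which embed linearly in $\ell_p$ and satisfy $Z\simeq_{\rm ult}Y$. It is also the coarse class of $Y$, although the two notions differ for general separable spaces [K3].

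**Remark 5.2:** For $1<p<\infty$, quotients of $\ell_p$-sums embed in $\ell_p$-sums [JZ2]. So Theorem 3.6 applies to all subspaces of quotients of $\ell_p$. By (F1), two such spaces are uniformly homeomorphic if and only if their duals are.

**Remark 5.3:** The relation $=^+$ of equality of countable sets of reals is not reducible to $E_{K_\sigma}$ (see [GJS, Section 2]). Ferenczi and Galego reduced it to isomorphism between subspaces of $L_p$, $1\le p<2$. Corollary 4.5 shows that no construction with $\ell_p$-sums can do the same.

The corollary also applies to all subspaces of Johnson's non-Hilbertian $\ell_2$-sum [J], since they all have the approximation property. Isomorphism between the subspaces of that space is therefore Borel.

**Remark 5.4:** Three cases are not settled here. For subspaces of $\ell_p$ with $p>2$ we prove only the upper bounds. Theorem 3.6 does not cover subspaces of $c_0$ or $\ell_1$. And we obtain no upper bound for linear isomorphism in the absence of the approximation property. By Kalton's example [K1] and Theorem 3.6, that hypothesis cannot be removed from Theorem 4.4(2).

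This suggests asking whether it is also necessary for the upper bound.

**Problem 5.5:** Let $X$ be an $\ell_2$-sum such that isomorphism between subspaces of $\ell_2(X)$ is Borel. Must every subspace of $X$ have the compact approximation property?
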